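\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\E}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\IC}{\mathbb C}
\newcommand{\IR}{\mathbb R}
\newcommand{\IF}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathbf i}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\begin{document}
\title[An invariance principle for random matrices]{An invariance principle for products and polynomials of independent random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare finitely many independent random matrices, Hermitian or not, with their Gaussian counterparts. The entries are independent and subgaussian, may be discrete, and match only two Gaussian moments. The comparison covers every conjugation invariant analytic statistic of resolution $n^{-1.01}$, which is finer than the eigenvalue spacing. For all such statistics a matrix with fourth cumulant $\kappa$ behaves, after normalization, like $G+\frac{\kappa}{4n^2}(GG^*G-2nG)$ with $G$ Gaussian. On the logarithmic scale the comparison extends to stretched exponentially small probabilities. As a first consequence, local eigenvalue counts of self-adjoint polynomials, and their large deviations, reduce to the Gaussian case. As a second, the Kolmogorov distance over balls between the spectral distribution of a product of $m$ complex matrices and its limit is asymptotic to $1/\sqrt{2\pi mn}$, and is smaller by a power of $n$ in the bulk. The proof uses neither local laws nor Dyson Brownian motion.
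\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues of a product of $m$ independent $n\times n$ matrices with independent entries follow the $m$-th power of the Circular Law. Jalowy \cite{J} determined the speed of this convergence for Gaussian factors, where explicit formulas exist. For general factors he used the local law of \cite{GNT} and obtained weaker bounds, which exclude the edge of the spectrum. This situation is typical. Each fine property of a Gaussian model has to be carried over to other entries by a new argument, and each new function of the matrices requires a new local law. We ask whether this can be done once and for all: \emph{What does the spectrum remember about the distribution of the entries?}

Fix $m\in\mathbb N$ and $\IF\in\{\IR,\IC\}$, and put $\beta=\dim_\IR\IF$. Let $V=V_1\times\dots\times V_m$, where each $V_q$ consists either of all $n\times n$ matrices over $\IF$ or of the self-adjoint ones. Accordingly, let $G=(G_1,\dots,G_m)$ consist of independent Ginibre, GOE or GUE matrices with off-diagonal variance one. A \emph{position} is a triple $e=(q,a,b)$, with $a\le b$ in the self-adjoint case. We call $a$ and $b$ its endpoints.

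\begin{defi}[Condition (S)]
A random $X\in V$ satisfies condition (S) if its entries $x_e$ at distinct positions are independent and centered, $(\Re x_e,\Im x_e)$ has the same covariance as for the entry $g_e$ of $G$, and $\E\exp(|x_e|^2/C_0)\le2$ for a constant $C_0$.
\end{defi}

Let $\kappa_q$ be the average of $\E|x_e|^4-\E|g_e|^4$ over the off-diagonal positions of $X_q$. We set
\[
\hat X_q=\frac{\sqrt n\,X_q}{\|X_q\|_{\HS}},\qquad G^\kappa_q=G_q+\frac{\kappa_q}{4n^2}\big(G_qG_q^*G_q-2nG_q\big),
\]
with $\hat X_q=0$ if $X_q=0$. The matrices $\hat X_q$ and $X_q/\sqrt n$ differ by a factor $1+\mathcal O(1/n)$ in probability. The normalization cannot be omitted, since $\|X_q\|_{\HS}$ is deterministic for a matrix of signs. We write $\|A\|=\max_q\|A_q\|$ for the operator norm and $V_\IC=V\oplus\ii V$ for the complexification. \emph{Invariant} means invariant under simultaneous conjugation by $O(n)$ if $\IF=\IR$, and by $U(n)$ if $\IF=\IC$.

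\begin{defi}
Fix $b_0\ge0$. An invariant entire function $\Phi$ on $V_\IC$ is \emph{admissible} if
\[
|\Phi(A+\ii B)|\le\exp\big(n^{0.9}+n^{1.01}(1+\|A\|)^{b_0}\|B\|\big)
\]
for all $A,B\in V$ with $\|A\|\le n$ and $\|B\|\le1$.
\end{defi}

The basic example is $\tr f(P(A))$. Here $P$ is any fixed self-adjoint polynomial in the $A_q$ and $A_q^*$, possibly with matrix coefficients, and $f(x)=\int_{-\tau}^\tau e^{itx}d\sigma(t)$ with $|\sigma|\le n^C$. For Hermitian $H$ we have $\|e^{it(H+T)}\|\le e^{|t|\|T\|}$, so this function is admissible if its \emph{bandwidth} $\tau$ is $o(n^{1.01})$. Polynomials in such traces are admissible as well, provided that the bandwidths in each monomial add up to $o(n^{1.01})$ and the prefactor stays below $e^{n^{0.9}}$. By Hermitization, regularized logarithmic potentials of non-Hermitian polynomials are included.

Below, $n$ is large. The constants $c,C>0$ may change from line to line. They depend only on $m,C_0,b_0$ and on other parameters declared fixed.

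\subsection{The invariance principle}

For $0\le t\le1$ let $X^t=tX+\sqrt{1-t^2}\,G$, with $G$ independent of $X$.

\begin{thm}\label{thm:main}
The following statements hold uniformly over all $X$ satisfying (S) and all admissible $\Phi$.
\begin{enumerate}[(a)]
\item If $|\Phi|\le1$ on $V$, then $\E\Phi(\hat X)-\E\Phi(\hat G^\kappa)\to0$.
\item For $2\le p\le n^c$,
\[
|\E\Phi(\hat X)|\le e^{Cp^C}\|\Phi(\hat G)\|_{L^{p/(p-1)}}+e^{-n^{0.97}}.
\]
\item Let $0\le\Phi\le1$ on $V$ and $1\le S\le n^{0.9}$. If $\E\Phi(\hat G)\le e^{-S}$, then
\[
\E\Phi(\hat X)\le \exp(-S+CS^{1-c}).
\]
If $\E\Phi(\hat G)\ge e^{-S}$, then for some $t\in[1-n^{-4},1]$
\[
\E\Phi(\hat X^t)\ge \exp(-S-CS^{1-c}\log n).
\]
\end{enumerate}
\end{thm}

So at this resolution only one number per matrix is remembered, and its effect is an explicit deformation of size $1/n$. Part (b) transfers moment bounds, and with them rigidity estimates, from the Gaussian model. The noise in (c) is so small that it disappears in our applications.

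Let us relate this to earlier comparison results. The four moment theorems of Tao and Vu \cite{TV11,TV15}, extended to products in \cite{KOV}, reach the scale of the spacing. They need four matching moments and a local law for the model at hand. For a single matrix the moment condition has been removed by analyzing Gaussian divisible ensembles, see \cite{EY,CES,MO}. The principle of Brailovskaya and van Handel \cite{BvH} applies to very general models, on scales above the spacing. Recently Guionnet, Huang and Wang \cite{GHW} proved bulk universality for noncomposite polynomials in Wigner matrices, outside finitely many energies. Their theorem identifies the limit, which ours does not. On the other hand, Theorem \ref{thm:main} makes no assumption on the polynomial or on the location in the spectrum. It treats several polynomials jointly, and it applies to rare events.

The exponent $1.01$ is not optimized. It cannot exceed $3/2$, because $\cos(2\pi\sqrt n\tr\hat X_1)=1$ for a matrix of signs.

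\subsection{Eigenvalue counts of self-adjoint polynomials}

Let $P$ be a fixed self-adjoint polynomial as above, and let $N_{\mathcal I}$ count the eigenvalues of $P(A)$ in an interval $\mathcal I$. Put $\eps=10^{-3}$. Take any $E\in\IR$ and any scale $\eta\in[1/n,1]$, both possibly depending on $n$.

Let $\mathcal A\subseteq V$ be defined by a bounded number of conditions $N_{\mathcal I}\le k$ or $N_{\mathcal I}\ge k$ with $\mathcal I\subseteq[E-n^\eps\eta,E+n^\eps\eta]$. Moving all endpoints by $n^{-\eps}\eta$, so as to tighten or to relax the conditions, gives sets $\mathcal A^-\subseteq\mathcal A\subseteq\mathcal A^+$. Finally, let $\mathcal B$ be the overcrowding event that $N_{[E-u\eta,E+u\eta]}>n^\eps u^{3/2}$ for some $u\ge1$. The exponent $3/2$ allows for edges and cusps as well as the bulk.

\begin{thm}\label{thm:poly}
Let $X$ satisfy (S).
\begin{enumerate}[(a)]
\item If $\IP(\hat G\in\mathcal B)\to0$, then
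\[
\IP(\hat G^\kappa\in\mathcal A^-)-o(1)\le\IP(\hat X\in\mathcal A)\le\IP(\hat G^\kappa\in\mathcal A^+)+o(1).
\]
\item Let $\log^Cn\le S\le n^\eps/2$ and $\IP(\hat G\in\mathcal B)\le e^{-2S}$. Then
\begin{align*}
\IP(\hat G\in\mathcal A^+)\le e^{-S}&\ \Longrightarrow\ \IP(\hat X\in\mathcal A)\le e^{-(1-o(1))S},\\
\IP(\hat G\in\mathcal A^-)\ge e^{-S}&\ \Longrightarrow\ \IP(\hat X\in\mathcal A)\ge e^{-(1+o(1))S}.
\end{align*}
\end{enumerate}
\end{thm}

All hypotheses concern the Gaussian model. We have $\|\hat G^\kappa-G/\sqrt n\|=\mathcal O(1/n)$ in probability, so $\kappa$ is invisible wherever the spacing is much larger than $1/n$.

For one GOE or GUE matrix and $\eta=1/n$, the Minami type estimate of \cite{APSSS} gives $\IP(\hat G\in\mathcal B)\le e^{-n^\eps}$. Thus the probabilities of large gaps and of other local deviations are universal on the logarithmic scale, down to $\exp(-n^\eps/2)$. To our knowledge this is new even for a single Wigner matrix. For the largest eigenvalue, tails of polynomial size were compared in \cite{EX}, and at speed $n$ universality fails in general \cite{AGH}.

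\subsection{The exact rate of convergence for products}

We return to the setting of \cite{J}. Let $\mu^m_n$ be the empirical spectral distribution of $n^{-m/2}X_1\cdots X_m$, and let $\bar\mu_n^m$ be its mean for complex Ginibre factors. The limit $\mu^m_\infty$ has density $|z|^{2/m-2}/(\pi m)$ on the unit disc $B_1$. Put $D(\mu,\nu)=\sup_B|\mu(B)-\nu(B)|$, where $B$ ranges over all balls in $\IC$. An event has \emph{overwhelming probability} if it fails with probability $\mathcal O(n^{-Q})$ for every $Q$.

\begin{thm}\label{thm:rate}
Let $X_1,\dots,X_m$ be complex non-Hermitian matrices satisfying (S), each having i.i.d.\ entries with a fixed law. Put $c_m=1/(125m)$. With overwhelming probability,
\begin{equation}\label{eq:rate}
D(\mu_n^m,\bar\mu_n^m)\le n^{-1/2-c_m}.
\end{equation}
On the same event, for every fixed $r<1$,
\[
D(\mu_n^m,\mu_\infty^m)=\frac{1+o(1)}{\sqrt{2\pi mn}},\qquad\sup_{B\subseteq B_r}|\mu_n^m(B)-\mu_\infty^m(B)|\le2n^{-1/2-c_m}.
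\]
\end{thm}

The bound in \cite{J}, which builds on \cite{GJ}, is $n^{-1/2}\log^2n$ for balls whose boundary avoids the edge and the origin. It holds under weaker moment assumptions and also for real entries. Theorem \ref{thm:rate} includes both regions and identifies the constant. It also shows that the order $n^{-1/2}$ comes from the edge alone and is not the true rate in the bulk. The perimeter law for the number variance suggests the bulk rate $n^{-3/4+o(1)}$, which we do not reach. Variance bounds in the bulk for $m=1$ are given in \cite{CEK,LR}.

\subsection{Method of proof}

We expand the statistic in Hermite polynomials. In Section \ref{sec:low} we show that invariance makes the term of degree $d$ very small for $1\ll d\ll n$. This is a bound on a low-degree likelihood ratio in the sense of \cite{KWB}. Weingarten calculus was used for such bounds in \cite{KMW}, and our count of walks descends from \cite{FK}. Chen and Li \cite{CL} derive spectral consequences from low-degree bounds for one symmetric matrix, after adding a fixed amount of Gaussian noise.

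In Section \ref{sec:indep} we show that the higher degrees do not contribute. This is the main difficulty, because a statistic of resolution below $1/n$ has degree larger than $n$. The reliance on analyticity and extrapolation is akin to the polynomial method of \cite{CGTV}. Sections \ref{sec:poly} and \ref{sec:prod} contain the applications. Standard facts on subgaussian and Haar matrices are taken from \cite{Ver,Mec}.

\section{Invariant polynomials of low degree}\label{sec:low}

Give $V$ the scalar product for which the law $\gamma$ of $G$ is standard Gaussian. For real $F\in L^2(\gamma)$, let $F^{(d)}$ be its component in the $d$-th Wiener chaos and let $\mathcal T_d=\nabla^dF^{(d)}$. Then $\|\mathcal T_d\|^2=d!\,\|F^{(d)}\|_2^2$ and
\begin{equation}\label{eq:M}
\E F^{(d)}(X)=\frac{\langle M_d,\mathcal T_d\rangle}{d!},\qquad M_d=\E(X+\ii G)^{\otimes d}.
\end{equation}
Each coordinate of $M_d$ belongs to a sequence of $d$ positions. We call the set of these positions its \emph{support}. By (S), the coordinate vanishes unless all multiplicities $k$ in the sequence are at least three, and it is bounded by $C^d\prod k^{k/2}$. A \emph{truncation} of $M_d$ is obtained by setting to zero the coordinates whose support lies in some given family. We call $F$ \emph{homogeneous} if it is unchanged when any one of the $m$ matrices is multiplied by a positive number.

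\begin{prop}\label{prop:low}
Let $F$ be invariant and homogeneous, let $1\le d\le n/8$, and let $M$ be any truncation of $M_d$. Then
\[
\frac{|\langle M,\mathcal T_d\rangle|}{d!}\le C^d\Big(\frac1d+\frac dn\Big)^{cd}\max_{d'\le d}\|F^{(d')}\|_2 .
\]
\end{prop}

We first describe the invariant tensors. List the matrices $A_q$, divided by $\sqrt2$ in the real symmetric case, and also list $A_q^*$ in the complex non-Hermitian case. This embeds $V_\IC$ isometrically and equivariantly into $M_n(\IC)^{m'}$ with $m'\le2m$.

A \emph{diagram} $\sigma$ consists of a colouring of the $d$ tensor slots by $\{1,\dots,m'\}$ and a pairing of their $2d$ indices. For $\IF=\IC$, each pair must join a row index to a column index. Let $t_\sigma$ be $n^{-d/2}$ times the sum of all basis tensors with these colours whose paired indices agree. The $t_\sigma$ span the invariant tensors.

Their Gram matrix is $\Gamma(1/n)$. Here $\Gamma(x)_{\sigma\sigma'}=x^{\operatorname{dist}(\sigma,\sigma')}$ for equal colourings, and it is zero otherwise. The distance is the least number of switches of two pairs that turn one pairing into the other. The matrices $\Gamma(x)$ have a common orthonormal eigenbasis, with eigenvalues $\prod_{i=1}^d(1+c_ix)$ for certain integers $|c_i|\le2d$. See \cite{CoM,ZJ} for these facts.

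A diagram arranges the slots in cycles, and each cycle evaluates to a trace. A \emph{norm cycle} is a cycle of length two that evaluates to a multiple of $\|A_q\|^2_{\HS}$ for some $q$. Let $N(\sigma)$ be the number of norm cycles.

\begin{lem}\label{lem:walks}
If $\sigma$ has $\ell$ cycles, then $|\langle M,t_\sigma\rangle|\le C^dd^{\ell/2}$. If moreover $N(\sigma)\le d/4$, the bound holds with the additional factor $(1/d+d/n)^{d/16}$.
\end{lem}

\begin{proof}
An assignment of values to the paired indices is a system of $\ell$ closed walks on $\{1,\dots,n\}$, with one step per slot. Let $k_e$ be the multiplicity of the undirected edge $e$. Only systems with all $k_e\ge3$ contribute, and each contributes at most $C^dn^{-d/2}\prod_ek_e^{k_e/2}$.

Call a component of the resulting graph \emph{special} if it is a single non-loop edge of multiplicity four. Consider the systems with $v$ vertices in which exactly $y$ special components are covered by one walk of length four. We claim that together they contribute at most
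\begin{equation}\label{eq:walks}
C^d(d/n)^{d/2-v}d^{(\ell-y)/2}.
\end{equation}

Order the walks by decreasing length, and choose a starting point on each in a way specified below. The last step of a walk is called \emph{closing}. Record the following data:
\begin{itemize}
\item the vertex set, and the number $d_x$ of visits to each vertex $x$;
\item the slots at which the walks start;
\item for each step, whether it is a loop, a first traversal or a repeated traversal;
\item the list of the $k_e$, in order of first appearance.
\end{itemize}
There are at most $C^d\binom nv\le C^d(n/d)^v$ such records.

Given a record, generate a system at random as follows. Start each walk at $x$ with probability $d_x/d$. Loops and closing steps are forced. Any other first traversal goes to $x'$ with probability $d_{x'}/d$. Any other repeated traversal from $x$ uses the known edge $e$ with probability $k_e/(2d_x)$. Abort if an inconsistency occurs. For a system with this record we have $\sum_{e\ni x}k_e\le2d_x$, so the procedure can generate it. Let $\mathfrak p$ be the probability that it does.

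For $e=xx'$ put $\rho_e=d_xd_{x'}/(dk_e)\ge1/(2d)$. Let $h_e$ count the steps along $e$ that are closing or, if $e$ is not a loop, a first traversal. Charge the start of each walk to its closing step. Then every step from $x$ has probability at least $k_e/(2d_x)$, multiplied by $\rho_e$ if it is counted in $h_e$. The walks are closed, so the product of $d_x$ over all steps equals $\prod_e(dk_e\rho_e)^{k_e/2}$. Therefore
\begin{equation}\label{eq:kraft}
\prod_ek_e^{k_e/2}\le\mathfrak p\,2^dd^{d/2}\prod_e\rho_e^{k_e/2-h_e}.
\end{equation}

Let $\bar h_e$ be the mean of $h_e$ for uniformly random starting points. We choose starting points with $\prod\rho_e^{-h_e}\le\prod\rho_e^{-\bar h_e}$. Since $\sum_ek_e\rho_e\le d$, the edges with $\rho_e\ge1$ contribute at most $e^{d/2}$ to the last product in \eqref{eq:kraft}. Every other edge contributes at most $(2d)^{(\bar h_e-k_e/2)_+}$.

Let $j_e$ be the expected number of closing steps along $e$. Each step in a walk of length $\lambda$ adds $1/\lambda$ to it, so $\sum_ej_e=\ell$. We check that $\bar h_e-k_e/2\le j_e/2$ in all cases.
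\begin{itemize}
\item For a loop, $\bar h_e=j_e\le k_e$.
\item For any other edge with $k_e\ge4$, use $\bar h_e\le1+j_e$ and $j_e\le k_e/2$.
\item If $k_e=3$ and no walk of length two uses $e$, then $\bar h_e\le1+j_e$ and $j_e\le1$.
\item If $k_e=3$ and a walk of length two uses $e$, the remaining step lies in a longer walk and is the first traversal. Then $h_e=2$ and $j_e\ge1$.
\end{itemize}
On the $y$ distinguished edges we even have $h_e=k_e/2$ and $j_e=1$. Hence the last product in \eqref{eq:kraft} is at most $C^dd^{(\ell-y)/2}$. For each record the probabilities $\mathfrak p$ sum to at most one, and \eqref{eq:walks} follows.

A component with $d'$ steps that is not special has at most $3d'/8$ vertices. Indeed, in a tree all multiplicities are even, and any other component has at least as many edges as vertices. So $v\le d/2$, and at most $8(d/2-v)$ steps lie outside special components. This gives the first assertion.

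In a contributing system, the four steps of a special component belong to the same position. If they form two walks of length two, these are norm cycles. For $N(\sigma)\le d/4$ we conclude that $4y+8(d/2-v)\ge d/2$. The second assertion now follows from \eqref{eq:walks}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:low}]
Normalize the maximum to one. Put $u_\sigma=\langle M,t_\sigma\rangle/\sqrt{d!}$ and $w_\sigma=\langle t_\sigma,\mathcal T_d\rangle/\sqrt{d!}$. As $\mathcal T_d$ is invariant,
\begin{equation}\label{eq:uw}
\langle M,\mathcal T_d\rangle/d!=u^T\Gamma(1/n)^{-1}w .
\end{equation}
At most $C^dd^{d-\ell}$ diagrams have $\ell$ cycles. By Lemma \ref{lem:walks}, $\|u\|\le C^d$, and the restriction $u'$ of $u$ to $\{N\le d/4\}$ satisfies $\|u'\|\le C^d(1/d+d/n)^{d/16}$. Also $\|w\|^2\le\|\Gamma(1/n)\|\le2^d$.

Homogeneity means that $A_q\cdot\nabla_qF=0$ weakly. In Hermite coefficients this reads $\tr_q\mathcal T_d=-\mathcal N_q\mathcal T_{d-2}$. Here $\tr_q$ contracts two slots over $V_q$, and $\mathcal N_q$ multiplies each coordinate by its number of slots in $V_q$. Thus $\|\tr_q^s\mathcal T_d\|\le d^s\|\mathcal T_{d-2s}\|$.

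A norm cycle acts on $\mathcal T_d$ as $\tr_q/n$ or $\tr_q/(2n)$. If $N(\sigma)\ge d/8$, then $s=\lceil d/(8m)\rceil$ of the norm cycles share the same $q$. We sum over the choice of these cycles, and then over the diagrams on the remaining slots. For the restriction $w'$ of $w$ to $\{N\ge d/8\}$ this gives
\[
\|w'\|^2\le\frac{(Cd^2)^s}{s!}\,2^d\Big(\frac dn\Big)^{2s}\frac{(d-2s)!}{d!}\le C^d\Big(\frac d{n^2}\Big)^s.
\]

For complex $|x|\le1/(4d)$ we have $\|\Gamma(x)^{-1}\|\le2^d$. This settles the terms in \eqref{eq:uw} that contain $u'$ or $w'$. It also shows that the $r$-th Taylor coefficient of $\Gamma(x)^{-1}$ has norm at most $2^d(4d)^r$. By the triangle inequality, that coefficient vanishes at distances larger than $r$. One switch changes $N$ by at most two, so the supports of $u-u'$ and $w-w'$ have distance more than $d/16$. The remaining term is therefore at most $C^d(4d/n)^{d/16}$.
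\end{proof}

\section{Matrices with independent entries}\label{sec:indep}

The real and imaginary parts of an admissible function are admissible, so we may assume that $\Phi$ is real on $V$. Put $F(X)=e^{-n^{0.9}}\Phi(\hat X)$. This function is invariant, homogeneous and bounded by one. We fix the parameters
\[
\omega=n^{0.51},\qquad K_1=\lceil n^{0.977}\rceil,\qquad K_2=\lceil n^{0.978}\rceil,\qquad K_3=\lceil n^{0.9995}\rceil .
\]

Suppose that $X\in V$ satisfies $\min_q\|X_q\|_{\HS}\ge n/2$ and $\|X\|\le\Xi\sqrt n$ with $\Xi\ge1$. Adding $T\in V_\IC$ multiplies the quadratic form $\|X_q\|_{\HS}^2$ by $1+\mathcal O(\|T\|/\sqrt n)$. It therefore changes $\hat X$ by $\mathcal O(\Xi\|T\|/\sqrt n)$. Hence $F$ extends holomorphically, with
\begin{equation}\label{eq:analytic}
|F(X+T)|\le\exp\big(C\Xi^{b_0+1}\omega\|T\|\big)\qquad\text{for }\|T\|\le c\sqrt n/\Xi .
\end{equation}
We call $X$ \emph{regular} if these assumptions hold with $\Xi$ equal to a suitable large constant. A tuple satisfying (S) is regular with probability at least $1-e^{-n}$, even after a given set of $o(n^2)$ entries has been replaced by zeros.

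\begin{prop}\label{prop:exp}
If $X$ satisfies (S), then $\big|\E F(X)-\sum_{d<K_1}\E F^{(d)}(X)\big|\le e^{-K_1}$.
\end{prop}

Let $\mu_e$ and $\gamma_e$ be the laws of $x_e$ and $g_e$. We expand $\bigotimes_e\mu_e$ by going through the positions in a fixed order, while building a set $\mathcal S$ that is initially empty. Call a vertex \emph{medium} if it is an endpoint of at least $n^{1/4}$ positions of the current set $\mathcal S$. Call it \emph{heavy} if it is an endpoint of at least $n^{1/2}$ of them.

The next position $e$ is \emph{frozen} if $|\mathcal S|=K_1$, or if one of its endpoints is heavy, or if both are medium. At a frozen position we keep the factor $\mu_e$. At any other position we split into two terms, one with the factor $\gamma_e$ and one with $\mu_e-\gamma_e$. In the second term we add $e$ to $\mathcal S$. Each final term is determined by its set $\mathcal S$, and we obtain
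\begin{equation}\label{eq:tree}
\bigotimes_e\mu_e=\sum_{\mathcal S}\nu_{\mathcal S},\qquad\nu_{\mathcal S}=\bigotimes_{e\in\mathcal S}(\mu_e-\gamma_e)\otimes\bigotimes_{e\text{ frozen}}\mu_e\otimes\bigotimes_{\text{other }e}\gamma_e .
\end{equation}
There are at most $n^{CK_1}$ terms. Those with $|\mathcal S|=K_1$ contain many well spread differences. The others are Gaussian outside a small set of positions.

\begin{lem}\label{lem:long}
$\sum_{|\mathcal S|=K_1}|\nu_{\mathcal S}(F)|\le n^{-cK_1}$.
\end{lem}

\begin{proof}
Write $K=K_1$. Orient each $e\in\mathcal S$ towards an endpoint that was not medium when $e$ was added. The out-degrees and in-degrees then satisfy $o_a\le2n^{1/2}$ and $i_b\le2n^{1/4}$. For $e$ oriented from $a$ to $b$ put $\delta_e=o_ai_b$. By the Cauchy--Schwarz inequality, any $T\in V_\IC$ supported on $\mathcal S$ with $|T_e|\le\rho/\sqrt{\delta_e}$ has $\|T\|\le C\rho$.

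Condition on the entries outside $\mathcal S$, and let $X^0$ be the tuple that they form. Irregular $X^0$ contribute at most $2^Ke^{-n}$, which is negligible even after summing over $\mathcal S$. Let $X^0$ be regular. The measure $\mu_e-\gamma_e$ annihilates polynomials of degree two. Taylor's formula in each variable therefore bounds the integral over the entries in $\mathcal S$ by
\[
C^K\,\E\sup_{\theta\in[0,1]^{\mathcal S}}\Big|\Big(\prod_{e\in\mathcal S}(x_e\cdot\nabla_e)^3F\Big)\big(X^0+(\theta_ex_e)_e\big)\Big|,
\]
where the $x_e$ are independent with laws $(\mu_e+\gamma_e)/2$.

Apply \eqref{eq:analytic} with $\Xi=C(1+\|x\|_{\HS}/\sqrt n)$. Use Cauchy's estimate on the polydisc with radii $\rho/\sqrt{\delta_e}$, where $\rho=K/(\omega\Xi^{b_0+1})$. On this polydisc $|F|\le C^K$. Subgaussianity gives $\E\,\Xi^{3(b_0+1)K}\prod|x_e|^3\le C^K$. So the last display is at most
\[
(C\omega/K)^{3K}\prod_e\delta_e^{3/2}\le\big(C\omega^3K^{-3}n^{3/8}\big)^K\prod_e\delta_e .
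\]

There are at most $(Cn/K)^{2K}$ pairs of degree sequences. For each pair, the sum of $\prod\delta_e$ over the corresponding oriented sets is at most $(2m\sum_{a,b}o_ai_b)^K/K!\le(CK)^K$. The total is bounded by $(C\omega^3n^{19/8}K^{-4})^K\le(Cn^{-0.003})^K$.
\end{proof}

Write $F^{\le}=\sum_{d\le K_3}F^{(d)}$ and $F^>=F-F^{\le}$.

\begin{lem}\label{lem:short}
Let $X$ satisfy (S), and let $I_0\subseteq I\subseteq\{1,\dots,n\}$ with $|I|=K_2$ and $|I_0|\le3n^{0.477}$. Assume that at most $K_2^{3/2}$ positions with both endpoints in $I$ are non-Gaussian, and that every other non-Gaussian position has an endpoint in $I_0$. Then $|\E F^>(X)|\le e^{-K_2/5}$.
\end{lem}

\begin{proof}
Split $X$ into three independent parts. The part $A$ consists of the $I\times I$ blocks. The part $B$ is a $k\times n'$ matrix with $n'=n-K_2$ and $k\le2m|I_0|$. Its rows are those of the blocks $X_q[I_0,I^c]$ and, in the non-Hermitian case, those of $X_q[I^c,I_0]^*$. The rest $R$ is Gaussian. Note that $k^2=o(K_2)$.

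Let $f,f^{(d)},f^\le,f^>$ be the averages of $F,F^{(d)},F^\le,F^>$ over $R$. By invariance, they depend on $B$ only through $BB^*$. We will show that $f^>$ is tiny at the beginning of a path that leads from Gaussian data to $(A,B)$, and then extrapolate along the path.

\emph{Step 1: Gaussian data.} Let $F_I$ be the conditional expectation of $F(G)$ given all positions with an endpoint in $I$. We claim that
\begin{equation}\label{eq:smooth}
\|F_I^{(d)}\|_2\le n^{-cs}\|F^{(d)}\|_2,\qquad s=\min(d,K_3).
\end{equation}
Let $\Pi$ be the coordinate projection onto $I$. The tensor of $F^{(d)}_I$ arises from $\mathcal T_d$ by applying $\Pi\otimes1+(1-\Pi)\otimes\Pi$ in every slot. Its norm is at most a sum of $2^s$ terms $\|\Pi'\mathcal T_d\|$, where $\Pi'$ applies $\Pi$ to one index in each of the first $s$ slots.

By invariance, $\|\Pi'\mathcal T_d\|^2=\langle\mathcal T_d,\bar\Pi\mathcal T_d\rangle$, where $\bar\Pi$ is the Haar average of the conjugates of $\Pi'$. For a Haar matrix $U$,
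\[
\|\bar\Pi\|^2=\|\bar\Pi^2\|\le\E\|\Pi U\Pi\|^s\le(CK_3/n)^{s/2}.
\]
This proves \eqref{eq:smooth}. In particular, $\|F_I^>\|_2\le n^{-cK_3}$.

\emph{Step 2: The block $A$.} Let $A'$ be an independent Gaussian version of $A$, and put $A_\theta=A\sin\theta+A'\cos\theta$. We claim that there is a constant $\theta_0>0$ such that
\begin{equation}\label{eq:block}
|\E H(A_\theta)|\le e^{CK_2}\|H(A')\|_2,\qquad0\le\theta\le\theta_0,
\end{equation}
for every function $H$ that is invariant in dimension $K_2$.

For small $\theta$ the law of $A_\theta$ has a square integrable density with respect to that of $A'$. Hence $\E H(A_\theta)=\sum_d\sin^d\theta\,\E H^{(d)}(A)$. Let $Z,Z'$ be independent copies of the restriction of $A+\ii A'$ to the set $\mathcal C$ of its non-Gaussian positions. Let $O$ be the compression to $\mathcal C$ of the conjugation by a Haar matrix $U$ of size $K_2$. The projection of $\E Z^{\otimes d}$ onto the invariant tensors has squared norm $\E(Z\cdot OZ')^d$. By \eqref{eq:M} and the decoupled Hanson--Wright inequality,
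\[
|\E H^{(d)}(A)|^2\le\frac{\|H\|_2^2}{d!}\,\E|Z\cdot OZ'|^d\le\frac{\|H\|_2^2}{d!}\,\E\big(C\sqrt d\,\|O\|_{\HS}+Cd\big)^d .
\]
Each entry of $O$ has mean square at most $C/K_2^2$, so $\E\|O\|^2_{\HS}\le C|\mathcal C|^2/K_2^2\le CK_2$. Moreover, $\|O\|_{\HS}$ is a $C\sqrt{K_2}$-Lipschitz function of $U$. Concentration on each connected component of the group bounds its $L^d$ norm by $C\sqrt{K_2+d}$. The last display is thus at most
\[
C^d(1+K_2/d)^{d/2}\|H\|_2^2\le C^de^{K_2/2}\|H\|_2^2 .
\]
Summing over $d$ gives \eqref{eq:block}.

\emph{Step 3: The rows $B$.} Write $BB^*=TT^*$ with $T$ lower triangular and $T_{ii}\ge0$. We may replace $B$ by $(T,0)$. Let $T'$ be the same factor for an independent Gaussian matrix. By Bartlett's decomposition, $T'$ has density proportional to $\lambda(T)\prod_iT_{ii}^{-\beta(i-1)-1}$, where
\[
\log\lambda(T)=-\tfrac{\beta n'}2\big(\tr\Delta-\log\det(1+\Delta)\big),\qquad\Delta=TT^*/n'-1 .
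\]
This function is concave in $T$ and at most $-\frac\beta2\|T-\sqrt{n'}\|_{\HS}^2$.

Let $K_2\le u\le cn$. Apply the Hanson--Wright inequality to $\tr(\Theta\Delta)$, with $\Theta$ in a net of size $5^{k^2}$ of the Hermitian Hilbert--Schmidt unit sphere. It shows that $\|\Delta\|^2_{\HS}\le Cu/n$ outside an event of probability $e^{-2u}$. Hence, for a large constant $C_1$, the event
\[
\mathcal E_u=\big\{\lambda(T),\lambda(T')\ge e^{-C_1u},\quad\|A\|,\|A'\|\le C_1\sqrt u\big\}
\]
has probability at least $1-e^{-u}$.

The set $\{\lambda\ge e^{-C_1u}\}$ is convex and lies within Hilbert--Schmidt distance $C\sqrt u$ of $\sqrt{n'}$. On it, the density of $T'$ varies by a factor of at most $e^{Cu}$. Put $T_\theta=T\sin^2\theta+T'\cos^2\theta$. For fixed $T$ and $\theta\le\theta_0$, the map $T'\mapsto T_\theta$ has Jacobian at least $C^{-k^2}$. So the law of $T_\theta$ on $\mathcal E_u$ is at most $e^{Cu}$ times the law of $T'$.

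Let $h$ be a function of $A$ and $BB^*$. Suppose that the Gaussian average of $|h|$ over $B$ is at most $H(A)$, with $H$ invariant. Together with \eqref{eq:block} we obtain
\begin{equation}\label{eq:path}
\E|h(A_\theta,T_\theta)|\one_{\mathcal E_u}\le e^{Cu}\|H\|_2,\qquad0\le\theta\le\theta_0 .
\end{equation}

\emph{Step 4: Extrapolation.} Every trigonometric polynomial $g$ of degree $d$ satisfies the Remez inequality
\begin{equation}\label{eq:remez}
|g(\pi/2)|\le C^{d+1}\int_0^{\theta_0}|g(\theta)|\,d\theta .
\end{equation}
We work on $\mathcal E=\mathcal E_{K_2}$. The path $\theta\mapsto(A_\theta,T_\theta)$ is a trigonometric polynomial of degree two. Its nonconstant coefficients have operator norm at most $C\sqrt{K_2}$.

Discard the irregular $R$ from the average that defines $f$. This changes $f$ by at most $e^{-n}$. By \eqref{eq:analytic}, the resulting periodic function of $\theta$ is holomorphic on the strip $e^{2|\Im\theta|}\le n^{0.0005}$. There it is bounded by
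\[
\exp\big(C\omega\sqrt{K_2}\,n^{0.0005}\big)\le e^{CK_3}.
\]
Its Fourier series can therefore be cut off at degree $2K_3$ with an error of at most $n^{-cK_3}$. Also $f^\le(A_\theta,T_\theta)$ has degree at most $2K_3$. So $f^>(A_\theta,T_\theta)$ is uniformly within $n^{-cK_3}$ of a trigonometric polynomial of that degree.

Apply \eqref{eq:path} with $h=f^>$ and with $H$ the Gaussian conditional expectation of $|F_I^>|$ given the $I\times I$ blocks. Together with \eqref{eq:remez} and Step 1, this gives
\[
\E|f^>(A,T)|\one_{\mathcal E}\le C^{K_3}e^{CK_2}n^{-cK_3}\le e^{-K_2}.
\]

\emph{Step 5: The complement of $\mathcal E$.} Here $f$ contributes at most $e^{-K_2}$, and it remains to treat $f^\le$. Fix $p\in\mathbb N$. Apply \eqref{eq:path} and \eqref{eq:remez} to the polynomial $h=(f^{(d)})^{2p}$, with $H$ the conditional expectation of $(F_I^{(d)})^{2p}$. For $d\le K_3$, hypercontractivity and \eqref{eq:smooth} yield
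\[
\E(f^{(d)})^{2p}\one_{\mathcal E_u}\le e^{Cu}\big(C\sqrt p\,n^{-c}\big)^{2pd}\le e^{Cu},
\]
where $C$ does not depend on $p$. Choosing $p$ large gives $\|f^\le\one_{\mathcal E_u}\|_2\le e^{u/8}$. Hence $\E|f^\le|\one_{\mathcal E_{2u}\setminus\mathcal E_u}\le e^{-u/4}$.

We sum this over $u=K_2,2K_2,\dots$ up to order $n$. The remaining event has probability at most $e^{-cn}$. On it we use the crude bound $\E F^\le(X)^2\le n^{CK_3}$, which follows by estimating each Hermite monomial separately. These estimates add up to the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exp}]
Let $|\mathcal S|<K_1$. Then $\nu_{\mathcal S}$ is a signed sum of $2^{|\mathcal S|}$ product laws satisfying (S). Let $I_0$ be the set of heavy vertices, and let $I$ contain all endpoints of $\mathcal S$. There are at most $3n^{0.477}$ heavy vertices and at most $3n^{0.727}$ medium ones. So at most $Cn^{1.455}\le K_2^{3/2}$ positions inside $I$ are non-Gaussian, and Lemma \ref{lem:short} applies. Since $K_1\log n=o(K_2)$, we obtain from \eqref{eq:tree} and Lemma \ref{lem:long}
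\[
\E F(X)=\sum_{d\le K_3}\ \sum_{|\mathcal S|<K_1}\nu_{\mathcal S}(F^{(d)})+\mathcal O(n^{-cK_1}).
\]

Consider a Hermite monomial with support $\Sigma$. Its integral against $\nu_{\mathcal S}$ vanishes unless, among the positions that are not frozen, exactly those in $\Sigma$ were added to $\mathcal S$. This rule singles out one set $\mathcal S=\mathcal S(\Sigma)\subseteq\Sigma$. For that set, the integral equals the expectation under the law of $X$.

Hence the inner sum equals $\langle M,\mathcal T_d\rangle/d!$ for a truncation $M$ of $M_d$. For $d<K_1$ we have $M=M_d$. For $K_1\le d\le K_3$, Proposition \ref{prop:low} bounds the inner sum by $n^{-cd}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
From now on let $F=\Phi(\hat\cdot)$ and $a_d=\E F^{(d)}(X)$. The tuples $X^t$ satisfy (S) uniformly in $t$, and $\E F^{(d)}(X^t)=t^da_d$. By Proposition \ref{prop:exp},
\[
|\E\Phi(\hat X^t)-g(t)|\le e^{-n^{0.97}},\qquad g(t)=\sum_{d<K_1}a_dt^d,\qquad0\le t\le1 .
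\]

\emph{Parts (b) and (c).} Hypercontractivity gives $\|F^{(d)}\|_2\le p^{d/2}\|F\|_{p/(p-1)}$. For $p\le n^c$, Proposition \ref{prop:low} then implies
\[
\sup_{t\in\IC,\,|t|\le4}|g(t)|\le e^{Cp^C}\|F\|_{p/(p-1)} .
\]
This proves (b).

If $0\le F\le1$, then $\|F\|_{p/(p-1)}\le a_0^{1-1/p}$, where $a_0=g(0)=\E\Phi(\hat G)$. The choice $p=2+S^{c'}$ with small $c'$ gives the upper bound in (c). If $a_0\ge e^{-S}$, the same choice gives $|g|\le g(0)e^{CS^{1-c}}$ on the disc $|t|\le4$. Remove the slit $[1-n^{-4},1]$ from this disc. Seen from the origin, the slit has harmonic measure at least $c/\log n$. Since $\log|g|$ is subharmonic, $|g(t)|\ge g(0)\exp(-CS^{1-c}\log n)$ at some point of the slit. This is the lower bound.

\emph{Part (a).} Let $|F|\le1$. By Proposition \ref{prop:low} the series $\sum a_d$ converges uniformly, so it suffices to find $a_d$ for fixed $d$. Then $\Gamma(1/n)^{-1}=1+\mathcal O(1/n)$ in \eqref{eq:uw}, and $w_\sigma=\mathcal O(1/n)$ whenever $\sigma$ has a norm cycle. By \eqref{eq:walks}, only systems consisting of special components contribute to $u_\sigma$, up to $\mathcal O(n^{-1/2})$. So only those diagrams remain whose cycles all evaluate to multiples of some $\tr(A_qA_q^*)^2$. Each such cycle produces a factor $\kappa_q$.

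Let $\xi_q$ be the component of $n^{-2}\tr(G_qG_q^*)^2$ in the fourth chaos. Put $\alpha_q=\beta/4$ in the non-Hermitian case and $\alpha_q=\beta/8$ in the self-adjoint case. On four given slots there are $6$ such cycles for real Ginibre, $12$ for complex Ginibre, $6$ for GUE and $48$ for GOE. The last ones carry the weight $1/16$ from our embedding. In each case the weighted count is $4!\,\alpha_q$. Consequently
\[
a_d=\sum_{4(k_1+\dots+k_m)=d}\E\Big[F\prod_q\frac{(\alpha_q\kappa_q)^{k_q}}{k_q!}\big(\xi_q^{k_q}\big)^{(4k_q)}\Big]+o(1).
\]

By Wick's formula, the $\xi_q$ converge in moments to independent centered normal variables of variance $1/\alpha_q$. By \cite{NP}, the nontrivial contractions of their kernels tend to zero. The product formula then shows that $(\xi_q^k)^{(4k)}$ equals the $k$-th monic Hermite polynomial of variance $1/\alpha_q$ in $\xi_q$, up to $o(1)$ in $L^2$. Summing the generating series gives
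\begin{equation}\label{eq:tilt}
\E F(X)=\E\big[F(G)\Lambda(\xi)\one_{|\xi|\le r}\big]+o(1),\qquad\Lambda(\xi)=\prod_qe^{\alpha_q\kappa_q\xi_q-\alpha_q\kappa_q^2/2},
\end{equation}
where first $n\to\infty$ and then $r\to\infty$.

It remains to verify \eqref{eq:tilt} with $G^\kappa$ in place of $X$. By independence we may treat one factor and drop the index $q$. Write $G^\kappa=G+\kappa Y(G)$. On the convex set $\{\|G\|\le3\sqrt n\}$ we have $\|\nabla Y\|=\mathcal O(1/n)$, so the map is injective there. By a change of variables, the density of the image law with respect to $\gamma$, evaluated at $G^\kappa$, is
\[
\exp\Big(\kappa\big(G\cdot Y-\operatorname{div}Y\big)+\frac{\kappa^2}2\big(|Y|^2+\tr(\nabla Y)^2\big)+\mathcal O(1/n)\Big).
\]
The field $Y$ differs from its component in the third chaos by a linear map of Hilbert--Schmidt norm $\mathcal O(1/n)$. Hence $G\cdot Y-\operatorname{div}Y=\alpha\xi+o(1)$ in $L^2$. The second bracket is a polynomial in normalized traces, so it concentrates around its mean. By Gaussian integration by parts, this mean is $\E(G\cdot Y-\operatorname{div}Y)^2=\alpha+o(1)$.

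The moments $1,2,5$ of the Marchenko--Pastur law give $\xi(G^\kappa)=\xi(G)+\kappa+o(1)$ in probability. Thus the density equals $\Lambda(\xi(G^\kappa))(1+o(1))$ in probability. By Le Cam's first lemma the laws of $G^\kappa$ and $G$ are mutually contiguous, and \eqref{eq:tilt} holds for $G^\kappa$.
\end{proof}

\section{Self-adjoint polynomials}\label{sec:poly}

We will use the entire function
\[
\phi(x)=\frac{1-\cos x/\cosh1}{1+x^2}.
\]
It has bandwidth one, and on $\IR$ it is comparable to $1/(1+x^2)$. We also use a standard approximation result, see \cite{ErY}. The indicator of an interval is approximated on $[-r,r]$ by a polynomial of degree $Cr\log(1/\delta)$ with values in $[0,1]$. The error is at most $\delta$ at distance at least $1/4$ from the jumps.

\begin{proof}[Proof of Theorem \ref{thm:poly}]
A count can be as large as $n$, so we cannot simply insert it into a polynomial step function. We first build a cutoff. Put $H=(P(A)-E)/\eta$ and
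\[
y_i=n^{-2\eps-3i\eps/2}\tr\phi(n^{-i\eps}H),\qquad1\le i\le667 .
\]
On all of $V$ we have $0\le y_i\le Cn^{3\eps/2}y_{i+1}$ and $y_{667}=o(1)$. Outside $\mathcal B$, every $y_i$ is $o(1)$.

For each condition in $\mathcal A$, take the rescaled interval halfway between those of $\mathcal A$ and $\mathcal A^+$. Convolve its indicator with a nonnegative Schwartz kernel of integral one, scaled to bandwidth $n^{2\eps}$. For the resulting function $f$, the trace $\tr f(H)$ lies between the two counts up to $o(1)$. Also $0\le\tr f(H)\le Cn^{7\eps/2}y_1+1$. Hence there is a polynomial $\Theta$ of degree $p_0=n^{5\eps}$ in these traces such that, whenever $y_1\le1$,
\[
0\le\Theta\le1,\qquad\one_{\mathcal A}-e^{-2n^\eps}\le\Theta\le\one_{\mathcal A^+}+e^{-2n^\eps}.
\]

Next put $p_i=n^{4i\eps/5}p_0$ and $\delta_i=\exp(-p_{i-1}\log^2n)$. Approximating an even step function of $\sqrt y$ yields a polynomial $\Psi_i(y)$ of degree at most $p_i$ with the following properties. It takes values in $[0,1]$ on $[0,Cn^{3\eps/2}]$. It is at least $1-\delta_i$ on $[0,1/16]$, and at most $\delta_i$ on $[1,Cn^{3\eps/2}]$.

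Let $\Psi=\prod_i\Psi_i(y_i)$. Suppose that some $y_i$ exceeds one, and take the largest such $i$. The $i$-th factor is at most $\delta_i$, and the later ones are at most one. The earlier factors and $\Theta$ are at most $n^{Cp_{i-1}}$ in absolute value. So both $\Psi$ and $\Psi\Theta$ are $\mathcal O(e^{-p_0})$ in this case.

Set $\Phi^-=\Psi\Theta$, $\Phi^+=1-\Psi(1-\Theta)$ and $\delta=e^{-n^\eps}$. After a negligible affine change, these functions take values in $[0,1]$ on $V$ and satisfy
\[
\one_{\mathcal A}-\one_{\mathcal B}-\delta\le\Phi^-\le\one_{\mathcal A^+}+\delta,\qquad\one_{\mathcal A}-\delta\le\Phi^+\le\one_{\mathcal A^+}+\one_{\mathcal B}+\delta .
\]
Their total bandwidth is at most $C\eta^{-1}(p_0n^{2\eps}+\sum_ip_in^{-i\eps})\le Cn^{1.007}$. Their prefactor is at most $n^{Cp_{667}}\le e^{n^{0.6}}$. Thus they are admissible.

The upper bounds follow from Theorem \ref{thm:main}(a) and (c), applied to $\Phi^+$. In (a) we also use that $\IP(\hat G^\kappa\in\mathcal B)\to0$, by contiguity.

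For the lower bounds, construct $\Phi^-$ with $(\mathcal A,\mathcal A^+)$ replaced by $(\mathcal A^-,\mathcal A')$, where $\mathcal A'$ lies halfway between $\mathcal A^-$ and $\mathcal A$. For $t\ge1-n^{-4}$ we have $\|P(\hat X^t)-P(\hat X)\|\le Cn^{-2}$ with probability at least $1-2e^{-n}$. On this event $\hat X^t\in\mathcal A'$ implies $\hat X\in\mathcal A$. Theorem \ref{thm:main} gives the claim, since $S^{1-c}\log n=o(S)$.
\end{proof}

\section{Products of non-Hermitian matrices}\label{sec:prod}

We write $Y\prec Y'$ if, for every $\epsilon>0$, the bound $|Y|\le n^\epsilon Y'$ holds with overwhelming probability, uniformly in the parameters. As in \cite{GNT,J}, let $\mathbf W(A)$ be the $mn\times mn$ matrix with the block $A_q$ in place $(q,q+1)$, where indices are taken modulo $m$. Its eigenvalues $\zeta$ are the $m$-th roots of the eigenvalues $\lambda_i$ of $A_1\cdots A_m$. Let $s_1(z)\le s_2(z)\le\dots$ be the singular values of $\mathbf W-z$. We put
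\[
L=n^{0.009},\qquad\delta=n^{-1/2}/L,\qquad r_0=n^{-0.4},\qquad\psi(z)=\sum_j\phi\big(nLs_j(z)\big)^{100}.
\]

For $A=G/\sqrt n$ we recall the following facts from \cite{AB,ARRS}. There is a decomposition $A_q=U_qT_qU_{q+1}^*$ with $U_q$ unitary and $T_q$ upper triangular. The entries above the diagonals are independent Gaussians of variance $1/n$. They are independent of the diagonal vectors $t_i=((T_q)_{ii})_q\in\IC^m$. These vectors have joint density proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^2e^{-n\sum|t_i|^2}$, where $\lambda_i=\prod_qt_{iq}$.

Consequently, for a uniformly chosen $i$, the numbers $n|t_{iq}|^2$ are distributed like $m$ independent Gamma variables with a common parameter, which is uniform on $\{1,\dots,n\}$. The $\lambda_i$ form a determinantal process with a Hermitian projection kernel $\mathcal K$. By Hadamard's inequality,
\begin{equation}\label{eq:had}
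\E\prod_i(1+h(\lambda_i))\le\exp\Big(n\int h\,d\bar\mu^m_n\Big),\qquad h\ge0 .
\end{equation}
The density of $\bar\mu_n^m$ is $\pi^{-1}n^{m-1}G^{m,0}_{0,m}(x)\sum_{k<n}x^k/k!^m$ with $x=n^m|\lambda|^2$, where $G^{m,0}_{0,m}$ is the Meijer function with all parameters zero. We complete the series and use the classical asymptotics of both factors, see \cite{AB}. This gives
\begin{equation}\label{eq:dens}
\frac{d\bar\mu_n^m}{d^2\lambda}\le\frac{|\lambda|^{2/m-2}}{\pi m}\Big(1+\frac C{1+n|\lambda|^{2/m}}\Big).
\end{equation}

The next lemma says that a singular value below $1/(nL)$ has to be caused by nearby eigenvalues. Its proof adapts the recursion of \cite{CM,BD}.

\begin{lem}\label{lem:schur}
Let $A=G/\sqrt n$ and $r_0/2\le|z|\le C$. Then
\[
\psi(z)\prec\min\big(1,\Pi(z)/L^2\big),\qquad\Pi(z)=\prod_\zeta\max\Big(1,\frac2{n|\zeta-z|^2}\Big).
\]
\end{lem}

\begin{proof}
The matrix $\mathbf W$ is unitarily equivalent to a block upper triangular matrix, and we work in that basis. Its diagonal blocks are the $m\times m$ cyclic shifts $C_i$ with weights $t_{iq}$. We have
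\[
(C_i-z)^{-1}=(\lambda_i-z^m)^{-1}\sum_{h<m}z^{m-1-h}C_i^h .
\]
We restrict to the event that $|\lambda_i|\le2$ and $|t_{iq}|\le|\lambda_i|^{1/m}+n^{-0.45}$ for all $i,q$. It has overwhelming probability. Compare $C_i$ with the normal shift whose weights all have modulus $|\lambda_i|^{1/m}$. Since $n^{-0.45}=o(|z|)$, we get
\[
\frac1n\max_q\|(C_i-z)^{-1}e_q\|^2\le a_i:=\frac{1+o(1)}{mn}\sum_{\zeta^m=\lambda_i}\frac1{|\zeta-z|^2},
\]
with a deterministic $o(1)$. Put $\bar a_i=\min(1,a_i)\one_{|\lambda_i|\le2}$. By \eqref{eq:dens}, $\E\sum\bar a_i\le(1+o(1))\log n$ and $\E\sum\bar a_i^2\le C$.

Fix $k$. Let $g$ be an independent $mn\times k$ Gaussian matrix with entries of variance $1/n$. Split $y=(\mathbf W-z)^{-1}g$ into $m\times k$ blocks $y_i$, and put $Q_i=m+\sum_{l\ge i}y_l^*y_l$.

Condition on the diagonals and on the blocks $y_l$ with $l>i$. By back substitution, the rows of $(C_i-z)y_i$ are independent centered Gaussians whose covariances add up to $Q_{i+1}/n$. So $\chi_i=\tr(y_iQ_{i+1}^{-1}y_i^*)$ is a nonnegative Gaussian quadratic form with mean at most $ka_i$.

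With $b=\min(k,m)$ we have $\det Q_i\le(1+\chi_i/b)^b\det Q_{i+1}$. For fixed $p\in\mathbb N$, the conditional mean of $(1+\chi_i/b)^{bp}$ is at most $\max(1,a_i)^{bp}(1+kp\bar a_i+C\bar a_i^2)$. By \eqref{eq:had}, the $p$-th moment of $\det Q_1/\Pi(z)^b$ on our event is at most $n^{kp+o(1)}$.

On the other hand, the Cauchy--Binet formula gives
\[
\det Q_1\ge\det(y^*y)\ge n^{-k}|\det\tilde g|^2\prod_{j\le k}s_j(z)^{-2},
\]
where $\tilde g$ is a standard $k\times k$ Ginibre matrix independent of $\mathbf W$. Therefore
\begin{equation}\label{eq:sing}
\prod_{j\le k}\big(ns_j(z)\big)^{-2}\prec\Pi(z)^{\min(k,m)} .
\end{equation}
By \eqref{eq:had}, $\E\Pi(z)^{1/2}\le C$. Given $Q$, it follows from \eqref{eq:sing} with $k$ large that $ns_k(z)\ge n^{-0.001}$ with probability $1-\mathcal O(n^{-Q})$. The terms of $\psi(z)$ with $j\ge k$ then sum to at most $L^{-2}$. The remaining terms are bounded using \eqref{eq:sing} with $k=1$.
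\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
We first remove the normalization. With overwhelming probability, $\mathbf W(\hat X)=s\,\mathsf D\,\mathbf W(X/\sqrt n)\,\mathsf D^{-1}$, where the number $s$ and the diagonal matrix $\mathsf D$ are both $1+\mathcal O(n^{-0.9})$. Up to bounded factors in the singular values, normalization thus only replaces $z$ by $z/s$. Dilations map balls to balls. By \eqref{eq:dens}, this dilation changes their $\bar\mu_n^m$-measure by $\mathcal O(n^{-0.9})$. So it suffices to prove \eqref{eq:rate} for $\hat X$, with a slightly better exponent.

With overwhelming probability, the spectrum of $\mathbf W$ lies in a fixed disc $|z|\le R_0$. On a bounded region, every ball is enclosed between two members of a family of $n^C$ balls whose $\bar\mu_n^m$-measures differ by at most $1/n$. By a union bound we may therefore fix the ball $B$.

\emph{Regularization.} The boundary of $\Omega=\{z:z^m\in B\}$ lies on a real algebraic curve of degree $2m$. By \cite{Won}, the $w$-neighbourhood of such a curve has area at most $Crw$ inside any disc of radius $r\ge w$. Add the circles $|z|=2r_0$ and $|z|=2R_0$ to this curve. Let $\mathcal N$ be the part of the $2\delta$-neighbourhood of the union that lies in $r_0\le|z|\le3R_0$.

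Choose smooth compactly supported functions $f^\pm$ with values in $[0,1]$ such that $f^-\le\one_\Omega\le f^+$ on $|z|\le R_0$ and $|\Delta f^\pm|\le C\delta^{-2}\one_{\mathcal N}$. They can be taken to agree outside $\mathcal N\cup\{|z|\le2r_0\}$, a set of area $\mathcal O(\delta)$.

Let $\chi$ be a smooth cutoff supported in $[-1,1]$ and equal to one near zero. Put $l(x)=c_\chi+\int_0^1(1-\cos tx)\chi(t)\,dt/t$. For the right constant $c_\chi$,
\[
l(x)-\log|x|=\int_0^\infty\cos(tx)\,\frac{1-\chi(t)}t\,dt=\mathcal O\big(\phi(x)^{100}(1+\log_+|x|^{-1})\big).
\]
For $f=f^\pm$ define
\[
\mathcal L=\frac1{2\pi}\int\Delta f(z)\sum_jl\big(nLs_j(z)\big)\,d^2z-mn\bar\mu_n^m(B),\qquad\mathcal Z=\frac1{\delta^2}\int_{\mathcal N}\psi(z)\,d^2z .
\]
These are integrals of traces of functions of the Hermitization of $\mathbf W-z$, with bandwidth $\mathcal O(nL)$. All their fixed powers are admissible, and on normalized tuples $|\mathcal L|+\mathcal Z\le n^C$.

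We need the least singular value bound of Tao and Vu \cite[Theorem 2.1]{TV08}. It states that for all $C,Q$ there is $Q'$ such that $\|(X_q+M)^{-1}\|\le n^{Q'}$ with probability at least $1-n^{-Q}$, for every deterministic $M$ with $\|M\|\le n^C$. Write
\[
X_1\cdots X_m-w=\big(X_1-w(X_2\cdots X_m)^{-1}\big)X_2\cdots X_m,
\]
and similarly for the cyclic permutations. Together with the identity $(\mathbf W-z)^{-1}=(\mathbf W^m-z^m)^{-1}\sum_{h<m}z^{m-1-h}\mathbf W^h$, this gives a bound of the same kind for $1/s_1(z)$.

So for large $Q'$, the set $\{z\in\mathcal N:s_1(z)\le n^{-Q'}\}$ has area at most $n^{-Q}$ with probability at least $1-n^{-Q}$. This set is negligible, because $\sum_j\log_+(1/s_j)\le|\log|\det(\mathbf W-z)||+n^C$ has norm at most $n^C$ in $L^2(\mathcal N)$. Girko's formula now gives, for both $\hat X$ and $\hat G$,
\begin{equation}\label{eq:girko}
\sum_\zeta f(\zeta)-mn\bar\mu_n^m(B)-\mathcal L\prec\mathcal Z+1 .
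\end{equation}

\emph{Gaussian factors.} By the first paragraph we may estimate $\mathcal Z$ for $G/\sqrt n$, after enlarging $\mathcal N$ by $\delta$. Cover $\mathcal N$ by $\mathcal O(\sqrt n)$ squares of a grid of mesh $n^{-1/2}$. For each square $\mathsf Q$ put
\[
Z_{\mathsf Q}=\delta^{-2}\int_{\mathsf Q\cap\mathcal N}\min(1,\Pi/L^2)\le CL .
\]
Fix $s<1$ and $p\in\mathbb N$. Suppose that the orbits of $z_1,\dots,z_p$ under rotation by $2\pi/m$ are $3/\sqrt n$-separated. Then $\E\prod_j\Pi(z_j)^s\le C$ by \eqref{eq:had} and \eqref{eq:dens}. For $p$ separated squares this gives $\E\prod Z_{\mathsf Q_j}\le CL^{(1-2s)p}$. Each square is separated from all but boundedly many others. Expanding $(\sum Z_{\mathsf Q})^p$, letting $s\uparrow1$ and using Lemma \ref{lem:schur}, we get $\mathcal Z\prec\sqrt n/L$.

Let $N_B$ be the number of $\lambda_i$ in $B$. We have
\[
\iint|z-z'|^2|\mathcal K(z,z')|^2=2\,\E\Big|\sum_i\lambda_i\Big|^2=2 .
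\]
By \eqref{eq:dens}, the $w$-neighbourhood of $\partial B$ has $\bar\mu^m_n$-measure at most $Cw^{1/m}$. For $w=n^{-m/(2m+1)}$ it follows that
\[
\operatorname{Var}N_B=\iint_{B\times B^c}|\mathcal K|^2\le Cnw^{1/m}+2w^{-2}\le Cn^{2m/(2m+1)} .
\]
Counts of a determinantal process are sums of independent Bernoulli variables. As in \cite{J}, Bernstein's inequality applies. It gives $N_B-n\bar\mu_n^m(B)\prec n^{m/(2m+1)}$ and $\sum f^\pm(\zeta)-mN_B\prec n\delta$. In view of \eqref{eq:girko}, we have shown for $\hat G$ that
\begin{equation}\label{eq:final}
|\mathcal L|+\mathcal Z\prec n^{0.491}+n^{m/(2m+1)} .
\end{equation}

\emph{General factors.} Apply Theorem \ref{thm:main}(b) with $p=2$ to high even powers of $\mathcal L$ and $\mathcal Z$. It shows that \eqref{eq:final} also holds for $\hat X$. Now \eqref{eq:girko} and $\sum f^-(\zeta)\le mN_B\le\sum f^+(\zeta)$ prove \eqref{eq:rate}, since both exponents in \eqref{eq:final} are smaller than $1/2-c_m$.

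\emph{The mean.} By \eqref{eq:dens}, the positive part of $\bar\mu_n^m-\mu^m_\infty$ has mass $\mathcal O(\log n/n)$ inside $B_1$. Hence $D(\bar\mu_n^m,\mu_\infty^m)=\bar\mu_n^m(B_1^c)+\mathcal O(\log n/n)$. We apply the central limit theorem to the Gamma variables with parameter $n-x\sqrt n$. With a standard normal variable $Z$, dominated convergence yields
\[
\sqrt n\,\bar\mu_n^m(B_1^c)\to\int_0^\infty\IP(Z>\sqrt m\,x)\,dx=\frac1{\sqrt{2\pi m}} .
\]
Finally, $|\bar\mu_n^m(B_r)-\mu^m_\infty(B_r)|=\mathcal O(\log^{3/2}n/n)$ for fixed $r<1$ by \cite{J}. Together with the bound on the positive part, this shows that the total variation of $\bar\mu_n^m-\mu_\infty^m$ on $B_r$ is of the same order. Both remaining claims now follow from \eqref{eq:rate}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ARRS} K. Adhikari, N. K. Reddy, T. R. Reddy, K. Saha, Determinantal point processes in the plane from products of random matrices, Ann. Inst. H. Poincar\'e Probab. Statist. 52 (2016).
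\bibitem{APSSS} M. Aizenman, R. Peled, J. Schenker, M. Shamis, S. Sodin, Matrix regularizing effects of Gaussian perturbations, Commun. Contemp. Math. 19 (2017).
\bibitem{AB} G. Akemann, Z. Burda, Universal microscopic correlation functions for products of independent Ginibre matrices, J. Phys. A 45 (2012).
\bibitem{AGH} F. Augeri, A. Guionnet, J. Husson, Large deviations for the largest eigenvalue of sub-Gaussian matrices, arXiv:1911.10591.
\bibitem{BD} P. Bourgade, G. Dubach, The distribution of overlaps between eigenvectors of Ginibre matrices, Probab. Theory Related Fields 177 (2020).
\bibitem{BvH} T. Brailovskaya, R. van Handel, Universality and sharp matrix concentration inequalities, Geom. Funct. Anal. 34 (2024).
\bibitem{CM} J. T. Chalker, B. Mehlig, Eigenvector statistics in non-Hermitian random matrix ensembles, Phys. Rev. Lett. 81 (1998).
\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp, R. van Handel, A new approach to strong convergence, arXiv:2405.16026.
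\bibitem{CL} X. Chen, S. Li, Low-degree hardness rules out eigenvalue tests but not eigenvector tests, arXiv:2611.34728.
\bibitem{CEK} G. Cipolloni, L. Erd\H{o}s, O. Kolupaiev, The eigenvalues of i.i.d. matrices are hyperuniform, arXiv:2602.17628.
\bibitem{CES} G. Cipolloni, L. Erd\H{o}s, D. Schr\"oder, Edge universality for non-Hermitian random matrices, Probab. Theory Related Fields 179 (2021).
\bibitem{CoM} B. Collins, S. Matsumoto, On some properties of orthogonal Weingarten functions, J. Math. Phys. 50 (2009).
\bibitem{EX} L. Erd\H{o}s, Y. Xu, Small deviation estimates for the largest eigenvalue of Wigner matrices, arXiv:2112.12093.
\bibitem{EY} L. Erd\H{o}s, H.-T. Yau, A Dynamical Approach to Random Matrix Theory, AMS, 2017.
\bibitem{ErY} A. Eremenko, P. Yuditskii, Uniform approximation of $\operatorname{sgn}x$ by polynomials and entire functions, J. Anal. Math. 101 (2007).
\bibitem{FK} Z. F\"uredi, J. Koml\'os, The eigenvalues of random symmetric matrices, Combinatorica 1 (1981).
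\bibitem{GJ} F. G\"otze, J. Jalowy, Rate of convergence to the Circular Law via smoothing inequalities for log-potentials, arXiv:1807.00489.
\bibitem{GNT} F. G\"otze, A. Naumov, A. Tikhomirov, Local laws for non-Hermitian random matrices and their products, Random Matrices Theory Appl. 9 (2020).
\bibitem{GHW} A. Guionnet, J. Huang, X. Wang, Bulk universality for polynomials of Wigner matrices, arXiv:2612.10014.
\bibitem{J} J. Jalowy, Rate of convergence for products of independent non-Hermitian random matrices, arXiv:1912.09300.
\bibitem{KOV} P. Kopel, S. O'Rourke, V. Vu, Random matrix products: universality and least singular values, Ann. Probab. 48 (2020).
\bibitem{KMW} D. Kunisky, C. Moore, A. S. Wein, Tensor cumulants for statistical inference on invariant distributions, arXiv:2404.18735.
\bibitem{KWB} D. Kunisky, A. S. Wein, A. S. Bandeira, Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio, arXiv:1907.11636.
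\bibitem{LR} R. Lachi\`eze-Rey, From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes, arXiv:2606.22940.
\bibitem{MO} A. Maltsev, M. Osman, Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries, arXiv:2310.11429.
\bibitem{Mec} E. Meckes, The Random Matrix Theory of the Classical Compact Groups, Cambridge University Press, 2019.
\bibitem{NP} D. Nualart, G. Peccati, Central limit theorems for sequences of multiple stochastic integrals, Ann. Probab. 33 (2005).
\bibitem{TV08} T. Tao, V. Vu, Random matrices: the circular law, Commun. Contemp. Math. 10 (2008).
\bibitem{TV11} T. Tao, V. Vu, Random matrices: universality of local eigenvalue statistics, Acta Math. 206 (2011).
\bibitem{TV15} T. Tao, V. Vu, Random matrices: universality of local spectral statistics of non-Hermitian matrices, Ann. Probab. 43 (2015).
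\bibitem{Ver} R. Vershynin, High-Dimensional Probability, Cambridge University Press, 2018.
\bibitem{Won} R. Wongkew, Volumes of tubular neighbourhoods of real algebraic varieties, Pacific J. Math. 159 (1993).
\bibitem{ZJ} P. Zinn-Justin, Jucys--Murphy elements and Weingarten matrices, Lett. Math. Phys. 91 (2010).
\end{thebibliography}
\end{document}
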